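\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem*{thma}{Theorem A}
\newtheorem*{denjoy}{Denjoy's Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}[cor]{Lemma}
\newtheorem{prop}[cor]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{quest}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\MM}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Real-Analytic Denjoy Counterexamples on the Two-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

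\begin{abstract}
By Denjoy's Theorem, a $C^2$ circle diffeomorphism without periodic points has no wandering interval. Norton and Sullivan asked whether enough smoothness likewise prevents one from blowing up an orbit of a minimal translation of the two-torus to wandering disks; the examples in the literature are of class $C^{3-\epsilon}$. We show that even real-analyticity does not prevent it. We construct real-analytic diffeomorphisms, arbitrarily close to the identity on an arbitrarily wide complex strip, that are semi-conjugate to a minimal translation by a map whose only non-trivial fibers form one orbit of closed disks. Their unique minimal set is a Sierpi\'nski set.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

An orientation preserving homeomorphism of the circle without periodic points is, by the work of Poincar\'e, semi-conjugate to an irrational rotation. The semi-conjugacy fails to be injective exactly when there is a wandering interval, and the minimal set is then a Cantor set. A small amount of smoothness excludes this case \cite{denjoy}.

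\begin{denjoy}
A $C^2$ diffeomorphism of the circle without periodic points is conjugate to an irrational rotation.
\end{denjoy}

There are counterexamples of class $C^{2-\epsilon}$, see \cite{herman}. If critical points are allowed, then wandering intervals occur for $C^\infty$ homeomorphisms, as shown by G.~Hall \cite{hall}, but not for real-analytic ones, as shown by J.-C.~Yoccoz \cite{yoccoz84}. So in dimension one analyticity is a stronger obstruction than infinite smoothness.

\medskip

Now let $\T^2=\R^2/\Z^2$. We call $\alpha=(\alpha',\alpha'')\in\R^2$ \emph{irrational} if $1,\alpha',\alpha''$ are rationally independent, which means that the translation $T_\alpha$ of $\T^2$ is minimal. A homeomorphism isotopic to the identity is \emph{non-resonant} if its rotation set is a single irrational vector. The minimal sets of such homeomorphisms were classified by F.~Kwakkel \cite{kwakkel}. The basic non-minimal examples come from blowing up an orbit of $T_\alpha$ to disks, and they are described by the following two notions.

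\begin{defn}[Denjoy type \cite{ns}]
A homeomorphism $f$ of $\T^2$ is of \emph{Denjoy type} if there are an irrational vector $\alpha$ and a continuous map $h\colon\T^2\to\T^2$, homotopic to the identity, such that $h\circ f=T_\alpha\circ h$ and the set of points with more than one preimage under $h$ is non-empty and countable.
\end{defn}

\begin{defn}[Sierpi\'nski set \cite{bnw,kwakkel}]
A \emph{Sierpi\'nski set} is a continuum $\T^2\setminus\bigcup_k\Int D_k$, where the $D_k$ are pairwise disjoint closed topological disks whose diameters tend to zero and whose interiors have dense union.
\end{defn}

The two-dimensional Denjoy problem asks how smooth a map of Denjoy type can be. P.~McSwiggen \cite{mcs1} constructed diffeomorphisms of class $C^{3-\epsilon}$ with wandering domains, and examples of class $C^{d+1-\epsilon}$ on $\T^d$ \cite{mcs2}. A.~Norton and D.~Sullivan \cite{ns} proved that the wandering domains of a $C^3$ diffeomorphism of Denjoy type cannot be round, and raised the question whether $C^3$ diffeomorphisms of Denjoy type exist at all. See \cite{merenkov,navas} for further obstructions involving the shape of the domains. In the same direction, H.~Nakayama \cite[Conjecture 5]{nakayama} conjectured that a $C^3$ diffeomorphism of a closed surface has no locally connected minimal set other than a finite set, a finite union of circles, or the whole surface.

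Diffeomorphisms that are semi-conjugate but not conjugate to a minimal translation were found by J.~Wang and Z.~Zhang \cite{wz} in the $C^\infty$ category, and by J.~Wang and H.~Yang \cite{wy} in the analytic category. These preserve area, so they have no wandering domains.\footnote{The survey \cite[\S1.2]{dfvs} speaks of analytic diffeomorphisms of Denjoy type with a wandering disk. We know of no such example in the literature, and take the remark to refer to \cite{wz,wy}.} Wandering domains of surface diffeomorphisms are also known near homoclinic tangencies \cite{ks}, even for polynomial maps \cite{bb}, but these maps have periodic points.

\medskip

We solve the problem in the real-analytic category. For $a>0$, put
\[
\Sigma(a)=\{(x,y)\in\C^2 : |\im x|<a,\ |\im y|<a\}.
\]

\begin{thma}[Analytic Denjoy counterexamples]
Let $a,\delta>0$. There exist a real-analytic diffeomorphism $f$ of $\T^2$, an irrational vector $\alpha$, and a continuous map $h\colon\T^2\to\T^2$ homotopic to the identity, such that $h\circ f=T_\alpha\circ h$ and
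\begin{enumerate}
\item[\textup{(i)}] $f$ has a lift $F$ that extends holomorphically to $\Sigma(a)$, with $|F-\Id|\le\delta$ there;
\item[\textup{(ii)}] $D=h^{-1}(0)$ is a closed topological disk, its iterates $f^k(D)$, $k\in\Z$, are pairwise disjoint, and their diameters tend to zero as $|k|\to\infty$;
\item[\textup{(iii)}] every other fiber of $h$, that is, every fiber not of the form $f^k(D)$, is a single point.
\end{enumerate}
\end{thma}

Thus $f$ is a non-resonant diffeomorphism of Denjoy type, and $\Int D$ is a wandering domain. In particular, no regularity assumption alone yields a Denjoy theorem on $\T^2$. The first corollary disproves Nakayama's conjecture.

\begin{cor}[Locally connected minimal sets]\label{cor_sierp}
The diffeomorphism $f$ of Theorem A has a unique minimal set. This set equals the non-wandering set of $f$, and it is a locally connected Sierpi\'nski set.
\end{cor}

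The examples occur near every translation.

\begin{cor}[Perturbations of translations]\label{cor_dense}
Let $v\in\R^2$ and $a,\delta>0$. There is a real-analytic diffeomorphism of Denjoy type whose minimal set is a Sierpi\'nski set, and which has a lift $F$, holomorphic on $\Sigma(a)$, with $|F(z)-z-v|\le\delta$ on $\Sigma(a)$.
\end{cor}

\begin{cor}[Higher dimensions]\label{cor_higher}
For every $d\ge2$, there is a real-analytic diffeomorphism of $\T^d$ that is semi-conjugate to a minimal translation and has a wandering domain.
\end{cor}

Let us describe the construction. We build a sequence of maps $R_1=F,R_2,R_3,\dots$, each of which is a first return map of the previous one with the two coordinates exchanged. Each $R_n$ is very close to the identity on a complex strip. Its orbits travel horizontally and slow down in two narrow gates, and the return map is read off at a vertical circle, the \emph{cut}. In the first gate, a slow vertical flow opens a point of the vertical circle to an interval. In the second gate this is undone exactly. The return map at the cut can therefore be as close to the identity as analyticity requires, while halfway around the torus one of its tiny fundamental domains has been magnified to a definite size.

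The return map is installed by cutting the complex strip open and gluing it back differently. The essential point, proved in section~\ref{sec_renorm}, is that the constants in this gluing do not depend on the blow-up. In section~\ref{sec_exist} we iterate the procedure and determine the fibers of the semi-conjugacy.

Several ideas are borrowed. Prescribing a renormalization by holomorphic gluing goes back, in dimension one, to Voronin \cite{voronin}, Yoccoz \cite{yoccoz02} and P\'erez-Marco \cite{pm}. P.~Berger \cite{berger} used deformations of complex structures to build analytic surface maps. P.~Berger, N.~Gourmelon and M.~Helfter \cite{bgh} showed, in the smooth category, that maps close to the identity have arbitrary total renormalizations. From them we take the idea of magnifying a tiny perturbation by a slow transverse flow and its inverse. Lemma~\ref{lem_glue} is a special case of the Cartan-type splitting in \cite{forstneric}; we include a proof.

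\section{Maps with a prescribed renormalization}\label{sec_renorm}

\subsection{Preliminary results}

We use the maximum norm on $\R^2$ and $\C^2$. We write $e_1,e_2$ for the standard basis and $T_1,T_2$ for the translations by these vectors. A holomorphic map is \emph{real} if it commutes with complex conjugation.

Let $\A(a)$ be the set of real holomorphic maps $R\colon\Sigma(a)\to\C^2$ for which $R-\Id$ is bounded and $\Z^2$-periodic, and let $\|\cdot\|_a$ be the supremum norm on $\Sigma(a)$. If $a\ge1$ and $\|R-\Id\|_a\le1/10$, then Cauchy's estimate shows that $R|_{\R^2}$ is a lift of a real-analytic diffeomorphism of $\T^2$ isotopic to the identity.

Given $a\ge1$, we call $t>0$ \emph{$a$-admissible} if
\[
t\cosh^2\big(2\pi(a+2)\big)\le10^{-4}.
\]
In that case the time-one map $M_t$ of the vector field $t\cos^2(2\pi x)\,\partial_x$ belongs to $\A(a+1)$, and $\|M_t-\Id\|_{a+1}\le10^{-4}$. This is our model map. Its two circles of fixed points $x=\pm1/4$ will become the gates, and $x=\pm1/2$ will be the cut. The flow line through $x=0$ is
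\begin{equation}\label{eq_xi_inf}
\xi^\infty(\tau)=\frac{\arctan(2\pi t\tau)}{2\pi},\qquad\text{with }|\xi^\infty(\tau)-t\tau|\le14t^3\text{ for }|\tau|\le1 .
\end{equation}

We now open the gates. Let $w$ be a real trigonometric polynomial of period one, let $g^s$ be the flow of $w(y)\partial_y$ on $\R$, and let $N\ge100$ be an even integer. Define $\epsilon>0$ by $\epsilon(\epsilon+t)=N^{-2}$, so that
\[
\int_0^1\frac{dx}{\epsilon+t\cos^22\pi x}=N .
\]
Let $\xi$ solve $\xi'=\epsilon+t\cos^22\pi\xi$ with $\xi(0)=0$. It is an odd increasing diffeomorphism of $\R$, and $\xi(\tau+N/2)=\xi(\tau)+1/2$. Put
\[
\beta(\tau)=\kappa\int_\tau^{N/2}\sin2\pi\xi(s)\,ds,
\]
where $\kappa>0$ is determined by $\beta(0)=\log2$. The function $\beta$ is even and $N$-periodic, takes values in $[0,\log2]$, vanishes at $\pm N/2$, and satisfies $|\beta'|\le\kappa$. The map
\begin{equation}\label{eq_Gamma}
\Gamma(\tau,u)=\big(\xi(\tau),\,g^{\beta(\tau)}(u)\big)
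\end{equation}
is a real-analytic diffeomorphism of $\R^2$. It sends $\partial_\tau$ to the entire vector field
\[
Y=(\epsilon+t\cos^22\pi x)\,\partial_x-\kappa\sin(2\pi x)\,w(y)\,\partial_y .
\]
If $F_0$ denotes the time-one map of $Y$, then on $\R^2$ we have
\begin{equation}\label{eq_Gamma_rel}
\Gamma\circ T_1=F_0\circ\Gamma,\qquad\Gamma\circ T_2=T_2\circ\Gamma,\qquad\Gamma\circ T_1^N=T_1\circ\Gamma .
\end{equation}
So $F_0$ is periodic on the torus. The next lemma says that for large $N$ the blow-up encoded in $w$ is invisible both in $F_0$ and near the cut. Let
\[
W=\{(x,y)\in\Sigma(a+2):|\re x+1/2|<1/8\}.
\]

\begin{lem}\label{lem_limit}
Fix $a\ge1$, an $a$-admissible $t$, and $w$. As $N\to\infty$, the following hold.
\begin{enumerate}
\item[\textup{(i)}] We have $\epsilon\to0$ and $\kappa\to0$. Moreover $\xi\to\xi^\infty$ and $\beta\to\log2$ uniformly on bounded sets, and $\|F_0-M_t\|_{a+1}\to0$.
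\item[\textup{(ii)}] For large $N$, the map $\Lambda=T_1^{N/2}\circ\Gamma^{-1}$ extends holomorphically from $W\cap\R^2$ to $W$. It converges uniformly on $W$ to
\[
\Lambda_\infty(x,y)=\Big(\frac{\tan2\pi x}{2\pi t},\,y\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Clearly $\epsilon\to0$. By monotone convergence,
\[
\frac{\log2}{\kappa}=\int_0^{1/2}\frac{\sin2\pi x}{\epsilon+t\cos^22\pi x}\,dx\longrightarrow\infty .
\]
Hence $Y\to t\cos^2(2\pi x)\partial_x$ uniformly on $\Sigma(a+2)$, and (i) follows. For (ii), we have on $W\cap\R^2$
\[
\Lambda(x,y)=\Big(\int_{-1/2}^x\frac{ds}{\epsilon+t\cos^22\pi s},\ g^{b(x)}(y)\Big),\qquad
b(x)=\kappa\int_{-1/2}^x\frac{\sin2\pi s\,ds}{\epsilon+t\cos^22\pi s}.
\]
On $W$ we have $|\cos^22\pi x|\ge1/2$. So for large $N$ both integrals are holomorphic on $W$, and $b\to0$ uniformly. As $w$ is entire and periodic, $g^b(y)$ is holomorphic for $|\im y|<a+2$ and small complex $b$, and it tends uniformly to $y$ as $b\to0$.
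\end{proof}

\subsection{A holomorphic gluing procedure}

Fix $a\ge1$. For $0\le s\le1$, define the cut-open strip and its left overlap by
\begin{align*}
U_s&=\{(x,y)\in\Sigma(a+s):|\re x|<1/2+(1+s)/20\},\\
V_s&=\{(x,y)\in\Sigma(a+s):|\re x+1/2|<(1+s)/20\}.
\end{align*}
These sets are convex, and $V_s=U_s\cap T_1^{-1}(U_s)$. The $d/20$-neighbourhood of $U_{s-d}$ lies in $U_s$, and the same holds for $V_{s-d}$ and $V_s$. In this subsection all maps are real and holomorphic, maps written $\varphi,\psi$ are $1$-periodic in $y$, and $\|\cdot\|$ is the supremum over the stated domain.

\begin{lem}\label{lem_glue}
There is a constant $C=C(a)$ with the following property. If $\Theta=\Id+\varphi$ is defined on $V_1$ and $\|\varphi\|\le1/C$, then there is a map $\Psi=\Id+\psi$ on $U_{1/4}$ with $\|\psi\|\le C\|\varphi\|$ and
\begin{equation}\label{eq_glue}
\Psi\circ T_1=T_1\circ\Psi\circ\Theta\quad\text{on }V_0 .
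\end{equation}
\end{lem}

\begin{proof}
We first solve the linearized equation. Let $\varphi$ be bounded on $V_s$ and let $0<d\le s$. The projection of $V_{s-d/2}$ to the $x$-plane is a rectangle. The line $\re x=-1/2$ divides its boundary into a left half $\gamma_-$ and a right half $\gamma_+$, both oriented from bottom to top. Put
\[
\psi_\pm(x,y)=\frac1{2i}\int_{\gamma_\pm}\varphi(\zeta,y)\cot\pi(\zeta-x)\,d\zeta .
\]
These maps are $1$-periodic in $x$ and holomorphic for $x\notin\gamma_\pm+\Z$. They are real, because conjugation reverses the two contours. By the residue theorem, $\psi_+-\psi_-$ equals $\varphi$ when $x$ lies in the rectangle, and it vanishes when $|\re x|<1/4$.

Define $\psi$ on $U_{s-d}$ to be $\psi_-$ where $\re x<1/4$ and $\psi_+$ where $\re x>-1/4$. In each case $x$ stays at distance at least $d/40$ from the integer translates of the contour used. Hence, with $C_0=C_0(a)$,
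\begin{equation}\label{eq_linear}
\psi\circ T_1-\psi=\varphi\ \text{ on }V_{s-d},\qquad\|\psi\|\le C_0\|\varphi\|/d .
\end{equation}

Next we apply Newton's method. Put $\Theta_0=\Theta$, $s_0=1$, $d_k=2^{-k-4}$ and $s_{k+1}=s_k-4d_k$, so that $s_k\ge1/2$. Suppose $\Theta_k=\Id+\varphi_k$ is defined on $V_{s_k}$ and that $\rho_k=\|\varphi_k\|$ satisfies $\rho_k\le8^{-k}\rho_0$. Let $\psi_k$ be given by \eqref{eq_linear} on $U_{s_k-d_k}$, and put $\Psi_k=\Id+\psi_k$. If $\rho_0$ is small in terms of $C_0$, then $\rho_k$ and $\|\psi_k\|$ are at most $d_k/100$. The map
\[
\Psi_k^+=T_1^{-1}\circ\Psi_k\circ T_1=\Id+\psi_k+\varphi_k
\]
moves the points of $V_{s_k-d_k}$ by at most $d_k/100$. By Cauchy's estimate and the contraction principle, it is injective on $V_{s_k-2d_k}$ and has an inverse $V_{s_k-3d_k}\to V_{s_k-2d_k}$. Put $\Theta_{k+1}=\Psi_k\circ\Theta_k\circ(\Psi_k^+)^{-1}$. Then
\[
\Theta_{k+1}-\Id=(\psi_k\circ\Theta_k-\psi_k)\circ(\Psi_k^+)^{-1}.
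\]
So Cauchy's estimate gives $\rho_{k+1}\le40C_0\rho_k^2/d_k^2$. This is at most $8^{-k-1}\rho_0$ if $\rho_0$ is small in terms of $C_0$, and the induction continues.

We have $\sum_k\|\psi_k\|\le32C_0\rho_0$, and every $\Psi_k$ is defined on $U_{1/2}$. Hence for small $\rho_0$ the compositions $\Psi^{(k)}=\Psi_{k-1}\circ\dots\circ\Psi_0$ are defined on $U_{1/4}$. They converge uniformly there to a map $\Psi$ with the required bound. The identities $\Theta_{k+1}\circ\Psi_k^+=\Psi_k\circ\Theta_k$ hold on $V_{1/2}$, and they give
\[
\Theta_k\circ T_1^{-1}\circ\Psi^{(k)}\circ T_1=\Psi^{(k)}\circ\Theta\quad\text{on }V_0.
\]
Letting $k\to\infty$ proves \eqref{eq_glue}.
\end{proof}

\subsection{Prescribing the return map}

In the next statement the order of the quantifiers is essential: $a'$ and $\delta'$ are chosen before $w$.

\begin{prop}\label{prop_renorm}
Let $a\ge1$, let $t$ be $a$-admissible, and let $0<\delta\le t/100$. There exist $a'\ge1$ and $0<\delta'\le1/10$ such that the following holds for every real trigonometric polynomial $w$ and every even $N\ge N_0(a,t,\delta,w)$.

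For each $\Phi\in\A(a')$ with $\|\Phi-\Id\|_{a'}\le\delta'$, there are $R\in\A(a)$ and a real holomorphic map $\Psi$ on $U_{1/4}$, commuting with $T_2$, such that
\begin{equation}\label{eq_bounds}
\|R-M_t\|_a\le\delta,\qquad\sup_{U_{1/4}}|\Psi-\Id|\le\delta,
\end{equation}
and such that $P=\Psi\circ\Gamma$ satisfies, for real $\tau$ and $u$,
\begin{align}
P(\tau+1,u)&=R(P(\tau,u))&&\text{if }|\tau|\le N/2+20,\label{eq_P1}\\
P(\tau+N,u)&=P(\Phi(\tau,u))+e_1&&\text{if }|\tau+N/2|\le20.\label{eq_P2}
\end{align}
\end{prop}

\begin{proof}
Choose $a'$ with $\Lambda_\infty(W)\subset\Sigma(a'-1)$. The derivative of $\Lambda_\infty$ is invertible on $W$, and the closure of $V_1$ is compact in $W$ modulo $T_2$. By Lemma~\ref{lem_limit}(ii) and the inverse function theorem, there are constants $c,C_1>0$, depending only on $a$ and $t$, with the following property. For large $N$ and $z\in V_1$, the local inverse of $\Lambda$ sending $\Lambda(z)$ to $z$ is defined and $C_1$-Lipschitz on the ball of radius $c$ about $\Lambda(z)$. Only the meaning of ``large'' depends on $w$.

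If $\delta'<c$, these local inverses define a real holomorphic map $\Theta=\Lambda^{-1}\circ\Phi\circ\Lambda$ on $V_1$. It commutes with $T_2$, and $|\Theta-\Id|\le C_1\delta'$. Since $\Phi$ commutes with $T_1$, we have $\Theta=\Gamma\circ\Phi\circ\Gamma^{-1}$ at real points. By \eqref{eq_Gamma_rel}, $\Theta$ commutes with $F_0$ at real points near the line $x=-1/2$.

Choose $\delta'$ so small that Lemma~\ref{lem_glue} applies to $\Theta$ and gives $|\Psi-\Id|\le\delta/10$. This choice depends only on $a$, $t$ and $\delta$. Take $N$ so large that $\epsilon\le t$ and $\|F_0-M_t\|_{a+1}\le\delta/2$. Then $\Psi$ is injective on $U_{1/8}$ and has an inverse $U_0\to U_{1/8}$, and $F_0(U_{1/8})\subset U_{1/4}$. So
\[
R=\Psi\circ F_0\circ\Psi^{-1}
\]
is real and holomorphic on $U_0$, and it commutes with $T_2$. As $F_0$ is $2$-Lipschitz on $U_{1/4}$, we get $|R-F_0|\le3\delta/10$. Hence $|R-M_t|\le\delta$ on $U_0$.

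Let $z=\Psi(\Theta(z'))$, with $z'$ real and near the line $x=-1/2$. By \eqref{eq_glue} we have $T_1z=\Psi(T_1z')$, and therefore
\[
R(T_1z)=\Psi T_1F_0(z')=T_1\Psi\Theta F_0(z')=T_1\Psi F_0\Theta(z')=T_1R(z).
\]
These points $z$ fill an open subset of $V_0\cap\R^2$. So $R\circ T_1=T_1\circ R$ on $V_0$ by the identity theorem, and $R$ extends to an element of $\A(a)$ satisfying \eqref{eq_bounds}.

Finally $0<\xi'\le2t$, so $|\xi(\tau)|\le0.51$ for $|\tau|\le N/2+21$. Thus \eqref{eq_P1} follows from the definition of $R$ and \eqref{eq_Gamma_rel}, and \eqref{eq_P2} follows from \eqref{eq_glue} and \eqref{eq_Gamma_rel}.
\end{proof}

We always take $N_0$ large enough that $\epsilon\le t$. The conclusions \eqref{eq_bounds}--\eqref{eq_P2} are preserved under locally uniform limits of $(\Phi,R,\Psi)$. By \eqref{eq_bounds} and Cauchy's estimate, $\Psi$ is $2$-bi-Lipschitz on the real strip $|x|\le0.55$. The following lemma expresses that $\Phi$ is a renormalization of $R$.

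\begin{lem}\label{lem_extend}
Suppose that $\Phi$, $R$ and $\Psi$ satisfy the conclusions of Proposition~\ref{prop_renorm}. Then $P$ extends from the strip $|\tau|\le N/2+20$ to a real-analytic diffeomorphism of $\R^2$ with
\[
P\circ T_1=R\circ P,\qquad P\circ T_2=T_2\circ P,\qquad P\circ\Phi=T_1^{-1}\circ R^N\circ P .
\]
Moreover, $P^{-1}$ maps the strip $|x|\le1/2$ into the strip $|\tau|\le N/2+1$.
\end{lem}

\begin{proof}
By \eqref{eq_P1}, the rule $P\circ T_1=R\circ P$ extends $P$ to a real-analytic local diffeomorphism of $\R^2$ commuting with $T_2$. By \eqref{eq_P2}, the third identity holds on an open set, hence everywhere.

Thus $P$ intertwines $T_1^N\circ\Phi^{-1}$ with $T_1$, and $T_2$ with $T_2$. The map $T_1^N\circ\Phi^{-1}$ increases $\tau$ by an amount between $N-1$ and $N+1$. So the images of a compact rectangle under the group generated by this map and $T_2$ cover $\R^2$, and it follows that $P$ is proper. A proper local diffeomorphism of $\R^2$ is a diffeomorphism.

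We have $\xi(N/2+1)=1/2+\xi(1)\ge1/2+t/2$ and $|\Psi-\Id|\le t/100$. So the preimage of the strip $|x|\le1/2$ misses the lines $\tau=\pm(N/2+1)$. This preimage is connected and contains the line $\tau=0$, which proves the last assertion.
\end{proof}

\section{Existence of analytic Denjoy counterexamples}\label{sec_exist}

\subsection{An analytic blow-up procedure}\label{subsec_tower}

Start with $a_1\ge1$, an $a_1$-admissible $t_1$, and $0<\delta_1\le10^{-4}$. We choose parameters inductively. The objects of section~\ref{sec_renorm} associated with $t_n,w_n,N_n$ are denoted by $\xi_n^\infty,\xi_n,\beta_n,g_n^s,\Gamma_n$, and so on. Put
\[
r_n=\xi_n^\infty(1/4),\qquad Q_n=[-r_n,r_n]\times[-1/4,1/4].
\]
The rectangles $Q_n$ will approximate the wandering disk.

At the beginning of stage $n$ we are given $a_n,t_n,\delta_n$. We are also given numbers $\ell_j\ge1$ and homeomorphisms $m_j\colon\partial Q_j\to\partial Q_{j+1}$ for $j<n$, which are defined at the end of stage $j$. Put $L_n=\ell_1\cdots\ell_{n-1}$ and $q_n=m_{n-1}\circ\dots\circ m_1$, with $L_1=1$ and $q_1=\Id$, and let
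\[
\mu_n=L_n^{-1}\min\big\{|q_n(p)-q_n(p')|:p,p'\in\partial Q_1,\ |p-p'|\ge1/(2n)\big\}>0 .
\]

\medskip
\noindent\emph{Step 1: the precision.} Choose $\eta_n>0$ with
\begin{equation}\label{eq_eta}
\eta_n\le t_n/2,\qquad100\,L_n\eta_n\le2^{-n}\min\{1,\mu_1,\dots,\mu_n\},
\end{equation}
and put $\theta_n=t_n\eta_n/100$. Let $B_n(y)=b_n\sin^2\pi y$, with $b_n$ determined by $B_n(1/4-\eta_n)=1/4+\eta_n$. Then $1/2<b_n<0.51$, and $B_n'\ge1$ on $[0.24,0.26]$. Hence
\begin{equation}\label{eq_B}
\begin{aligned}
B_n(y)&\ge1/4+\eta_n&&\text{if }\dist(y,\Z)\ge1/4-\eta_n,\\
B_n(y)&\le1/4-\eta_n&&\text{if }\dist(y,\Z)\le1/4-3\eta_n.
\end{aligned}
\end{equation}

\noindent\emph{Step 2: the next model.} Apply Proposition~\ref{prop_renorm} to $a_n$, $t_n$ and $\min\{\delta_n,\theta_n\}$. It gives numbers $a'$ and $\delta'$. Put $a_{n+1}=a'+1$. For an $a_{n+1}$-admissible $t_{n+1}$, define
\[
u_n(x,y)=x+t_{n+1}B_n(y),\qquad S_n(x,y)=(y,u_n(x,y)).
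\]
The map $S_n$ exchanges $T_1$ and $T_2$. It is $2$-Lipschitz on $\Sigma(a'+1)$, and $S_n^{-1}(\Sigma(a'))\subset\Sigma(a'+1/2)$. So we can choose an $a_{n+1}$-admissible $t_{n+1}\le\eta_n/100$ and $0<\delta_{n+1}\le10^{-4}$ so small that, for $R\in\A(a_{n+1})$,
\begin{equation}\label{eq_ball}
\|R-M_{t_{n+1}}\|_{a_{n+1}}\le\delta_{n+1}\ \Longrightarrow\ \|S_n\circ R\circ S_n^{-1}-\Id\|_{a'}\le\delta'.
\end{equation}

\noindent\emph{Step 3: the blow-up.} Put $\omega_n=t_{n+1}\eta_n/100$. By the Weierstrass theorem, there is a real trigonometric polynomial $w_n$ with $|w_n(u)-(1/2-u)|\le\omega_n$ on $[\omega_n,1-\omega_n]$. This interval is forward invariant under the flow $g_n^s$. Comparing with the linear equation $\dot u=1/2-u$ gives
\begin{equation}\label{eq_flow}
\big|g_n^s(u)-\tfrac12-e^{-s}(u-\tfrac12)\big|\le\omega_n\qquad\text{for }u\in[\omega_n,1-\omega_n],\ s\ge0 .
\end{equation}
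Put $G_n=g_n^{\log2}$. On $[\omega_n,1-\omega_n]$ it is within $\omega_n$ of $u\mapsto1/4+u/2$. So $G_n$ opens the tiny interval $[-\omega_n,\omega_n]$ to approximately $[-1/4,1/4]$. The map $g_n^s$ is increasing and commutes with integer translations. Hence, for $0\le s\le\log2$, \eqref{eq_flow} gives $|g_n^s-\Id|\le0.3$ and
\begin{equation}\label{eq_band}
|g_n^s(u)|\le1/4+v+\omega_n\qquad\text{if }|u|\le v\text{ and }\omega_n\le v\le1/2 .
\end{equation}

\noindent\emph{Step 4: the return time.} Choose an even $N_n\ge100$ so large that Proposition~\ref{prop_renorm} applies with $w_n$. By Lemma~\ref{lem_limit}(i) we may also require that $\kappa_n\le\eta_n/100$ and that
\begin{equation}\label{eq_central}
|\xi_n(\tau)-\xi_n^\infty(\tau)|\le\theta_n,\qquad|g_n^{\beta_n(\tau)}(u)-G_n(u)|\le\theta_n
\end{equation}
for $|\tau|\le10$ and all $u\in\R$.

\medskip
\noindent\emph{Step 5: the constants for the next stage.} The diffeomorphism $\Gamma_n\circ S_n$ maps the strip $|y|\le N_n/2+20$ onto a vertical strip and intertwines $T_1$ with $T_2$. So it is bi-Lipschitz there. Let $\ell_n$ be twice its bi-Lipschitz constant. The homeomorphism $m_n$ is given by the next lemma, which concerns the map
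\[
P_n^0(x,y)=\big(\xi_n^\infty(y),\,G_n(u_n(x,y))\big).
\]

\begin{lem}\label{lem_boundary}
There is a homeomorphism $m_n\colon\partial Q_n\to\partial Q_{n+1}$ such that $|P_n^0(m_n(q))-q|\le5\eta_n$ for all $q\in\partial Q_n$.
\end{lem}

\begin{proof}
Write $\eta=\eta_n$, $\omega=\omega_n$, $t'=t_{n+1}$ and $r'=r_{n+1}$. By \eqref{eq_xi_inf} we have $t'/4-14t'^3\le r'\le t'/4$. On $Q_{n+1}$ we have $|u_n|\le t'$. So by \eqref{eq_flow} and \eqref{eq_band}, the second coordinate of $P_n^0$ lies in $[-1/4-\eta,1/4+\eta]$. It is within $\eta$ of $1/4$ where $u_n\ge\omega$, and within $\eta$ of $-1/4$ where $u_n\le-\omega$.

On the side $x=r'$ we have $u_n\ge\omega$. By \eqref{eq_B}, the same holds on the sides $y=\pm1/4$. The image of these three sides is therefore an arc within $\eta$ of the top side of $Q_n$. It consists of a graph over $[-r_n,r_n]$ and two short vertical segments at its ends. This arc can be parametrized homeomorphically by the top side of $Q_n$, with an error of at most $3\eta$.

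Next consider the half side $x=-r'$, $0\le y\le1/4$. Along its image $c$, both coordinates are strictly increasing. For $y\le1/4-3\eta$, \eqref{eq_B} gives $u_n\le14t'^3-t'\eta\le-\omega$, so this part of $c$ is within $\eta$ of the bottom side of $Q_n$. For $y\ge1/4-3\eta$, we have $|\xi_n^\infty(y)-r_n|\le3t_n\eta$, so this part is within $\eta$ of the right side.

Thus $c$ lies within $\eta$ of the arc $c'\subset\partial Q_n$ that runs from $(0,-1/4)$ through $(r_n,-1/4)$ to $(r_n,1/4)$. Corresponding endpoints of $c$ and $c'$ are within $\eta$ of each other. Parametrize both arcs by the sum of the coordinates, and identify the two parameter intervals affinely. This changes the parameter by at most $2\eta$, and $c'$ is $1$-Lipschitz in its parameter. Corresponding points are then at distance at most $5\eta$.

The remaining half side is symmetric. The three parametrizations agree at their endpoints, and together they define $m_n$.
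\end{proof}

This completes stage $n$. We now realize all stages at once.

\begin{lem}\label{lem_tower}
There exist maps $R_n\in\A(a_n)$ with $\|R_n-M_{t_n}\|_{a_n}\le\delta_n$, and real-analytic diffeomorphisms $P_n$ of $\R^2$, such that
\begin{equation}\label{eq_tower}
P_nT_1=T_2P_n,\qquad P_nT_2=R_nP_n,\qquad P_nR_{n+1}=T_1^{-1}R_n^{N_n}P_n .
\end{equation}
On the strip $|y|\le N_n/2+20$, the map $P_n$ is $\ell_n$-bi-Lipschitz and satisfies
\begin{equation}\label{eq_formula}
\Big|P_n(x,y)-\Big(\xi_n(y),\,g_n^{\beta_n(y)}(u_n(x,y))\Big)\Big|\le\theta_n .
\end{equation}
Moreover, $P_n^{-1}$ maps the strip $|x|\le1/2$ into the strip $|y|\le N_n/2+1$.
\end{lem}

\begin{proof}
For each $k$, put $R_k^{(k)}=M_{t_k}$. For $n=k-1,\dots,1$ in turn, apply Proposition~\ref{prop_renorm} with $\Phi=S_nR_{n+1}^{(k)}S_n^{-1}$ to obtain $R_n^{(k)}$ and $\Psi_n^{(k)}$. This is allowed by \eqref{eq_ball} and \eqref{eq_bounds}.

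By Montel's theorem and a diagonal argument, there is a subsequence of $k$ along which $R_n^{(k)}$ and $\Psi_n^{(k)}$ converge locally uniformly for every $n$. The limits $R_n$ and $\Psi_n$ satisfy \eqref{eq_bounds}--\eqref{eq_P2} with $\Phi=S_nR_{n+1}S_n^{-1}$. Extend $\Psi_n\circ\Gamma_n$ by Lemma~\ref{lem_extend}, and let $P_n$ be the composition of this extension with $S_n$.
\end{proof}

By \eqref{eq_central} and \eqref{eq_formula},
\begin{equation}\label{eq_ideal}
|P_n-P_n^0|\le2\theta_n\qquad\text{for }|y|\le10 .
\end{equation}
Let $E_n=[-t_n,t_n]\times[-1/2,1/2]$, which contains the $\eta_n$-neighbourhood of $Q_n$. By \eqref{eq_band} and \eqref{eq_ideal} we have $P_n(E_{n+1})\subset E_n$. Consequently
\begin{equation}\label{eq_Pi}
\Pi_n=P_1\circ\dots\circ P_{n-1}\quad\text{is $L_n$-bi-Lipschitz on }E_n .
\end{equation}

\subsection{The semi-conjugacy to an irrational translation}

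The map $(p,q)\mapsto(1,p)/(N_n-q)$ sends $[0,1/2]^2$ into itself. By compactness there is a sequence $\alpha_n\in[0,1/2]^2$ such that this map sends $\alpha_{n+1}$ to $\alpha_n$ for every $n$. Define an invertible linear map $A_n$ by $A_ne_1=e_2$ and $A_ne_2=\alpha_n$. Then
\begin{equation}\label{eq_linear_model}
A_n\alpha_{n+1}=N_n\alpha_n-e_1 .
\end{equation}
These three relations are the linear counterpart of \eqref{eq_tower}. Since $|\alpha_n|\le1/(N_n-1/2)\le1/99$, we have
\begin{equation}\label{eq_contract}
\|A_n\|\le1.02,\qquad\|A_nA_{n+1}\|\le1/20 .
\end{equation}
Also, by \eqref{eq_linear_model},
\begin{equation}\label{eq_groups}
A_n(\Z^2+\Z\alpha_{n+1})\subset\Z^2+\Z\alpha_n .
\end{equation}

\begin{lem}\label{lem_semi}
The vector $\alpha_1$ is irrational. There are continuous maps $h_n\colon\R^2\to\R^2$, commuting with $T_1$ and $T_2$, such that
\[
|h_n-\Id|\le3,\qquad h_n\circ R_n=h_n+\alpha_n,\qquad h_n\circ P_n=A_n\circ h_{n+1}.
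\]
\end{lem}

\begin{proof}
Suppose a linear form takes integer values on $\Z^2+\Z\alpha_1$. By \eqref{eq_groups} it takes integer values on the columns of $A_1\cdots A_n$. These columns span $\R^2$ and tend to zero by \eqref{eq_contract}. So the form vanishes, which means that $\alpha_1$ is irrational.

Consider the Banach space of uniformly bounded sequences $v=(v_n)$ of $\Z^2$-periodic maps $\R^2\to\R^2$, not assumed continuous. For $z$ in the strip $Z=[-1/2,1/2)\times\R$, put $\zeta=P_n^{-1}(z)$ and
\[
(\TT v)_n(z)=A_n\big(\zeta+v_{n+1}(\zeta)\big)-z,
\]
and extend periodically in $x$. This map is also periodic in $y$, since $P_nT_1=T_2P_n$ and $A_ne_1=e_2$.

Write $z=(x,y)$ and $\zeta=(x',y')$, so that $A_n\zeta=x'e_2+y'\alpha_n$. Lemma~\ref{lem_tower} gives $|y'|\le N_n/2+1$, hence $|y'\alpha_n|\le0.52$. It also gives $|x'-y|\le0.31$. Therefore $|A_n\zeta-z|\le1.1$. By \eqref{eq_contract}, $\TT^2$ is a contraction that preserves the ball of radius $3$. So $\TT$ has a fixed point $v$ in this ball. Put $h_n=\Id+v_n$. Then $h_n=A_nh_{n+1}P_n^{-1}$ on $Z$.

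Let $d_n=h_n\circ R_n-h_n-\alpha_n$. These maps are periodic and uniformly bounded. For $z\in Z$, choose $j\in\{-1,0,1\}$ with $T_1^{-j}R_n(z)\in Z$. By \eqref{eq_tower},
\[
P_n^{-1}T_1^{-j}R_n(z)=T_2^{1-jN_n}R_{n+1}^j(\zeta).
\]
Hence
\[
h_n(R_nz)=je_1+(1-jN_n)\alpha_n+A_n\big(h_{n+1}(\zeta)+j\alpha_{n+1}+d\big),
\]
where $d$ is zero or is, up to sign, a value of $d_{n+1}$. By \eqref{eq_linear_model} this says that $d_n(z)=A_nd$. Applying this twice and using \eqref{eq_contract}, we get $\sup_n\sup|d_n|\le\frac1{20}\sup_n\sup|d_n|$. So all $d_n$ vanish.

By \eqref{eq_tower} and \eqref{eq_linear_model}, the map $A_nh_{n+1}P_n^{-1}$ now commutes with $T_1$. So it equals $h_n$ everywhere. Finally,
\[
h_n=A_n\cdots A_k\circ h_{k+1}\circ(P_n\cdots P_k)^{-1}.
\]
Replacing $h_{k+1}$ by the identity changes the right side by at most $3\|A_n\cdots A_k\|$, which tends to zero. Thus $h_n$ is a uniform limit of continuous maps.
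\end{proof}

\subsection{Topology of the fibers}

The fibers of $h_n$ are compact and have diameter at most $6$. The map $P_n$ sends fibers of $h_{n+1}$ onto fibers of $h_n$.

Let $X$ be a fiber of $h_1$. Let $X_1$ be an integer translate of $X$ that meets the square $[-1/2,1/2]^2$. Inductively, let $X_{n+1}$ be an integer translate of $P_n^{-1}(X_n)$ that meets this square. Let $H_n\times J_n$ be the smallest closed rectangle containing $X_n$. Let $I_n$ be the smallest interval containing the second coordinates of the points of $P_n^{-1}(X_n)$.

Then $I_n$ is an integer translate of $J_{n+1}$, and $I_n\subset[-N_n/2-7,N_n/2+7]$. So \eqref{eq_formula} applies on $P_n^{-1}(X_n)$. In particular, $H_n$ lies in the $\theta_n$-neighbourhood of $\xi_n(I_n)$, and
\begin{equation}\label{eq_width}
|H_n|\le2t_n|J_{n+1}|+2\theta_n\le13t_n .
\end{equation}
It follows that $u_n(H_{n+1}\times J_{n+1})$ is an interval of length at most $14t_{n+1}$.

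We call the level $n$ \emph{active} for $X$ if this interval comes within $\omega_n$ of an integer. Since $X_{n+1}$ meets the square, that integer can only be $0$. Active levels are those at which the blow-up may affect the fiber.

\begin{lem}\label{lem_active}
For every fiber $X$ the following hold.
\begin{enumerate}
\item[\textup{(i)}] If $n$ is not active, then $|J_n|\le\eta_n$. If moreover $I_n\subset[-10,10]$, then $\dist(y,\Z)\ge1/4-\eta_n$ for all $y\in J_n$.
\item[\textup{(ii)}] If $n$ is active, then $J_n\subset[-1/4-\eta_n,1/4+\eta_n]$.
\item[\textup{(iii)}] If $n-1$ and $n+1$ are active, then $n$ is active and $I_n=J_{n+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Up to one integer translation, the values of $u_n$ on $P_n^{-1}(X_n)$ lie in a subinterval of $[\omega_n,1-\omega_n]$ of length at most $14t_{n+1}$. On $I_n$, the function $\beta_n$ varies by at most $6\kappa_n$. So \eqref{eq_flow} and \eqref{eq_formula} give
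\[
|J_n|\le14t_{n+1}+3\kappa_n+2\omega_n+2\theta_n\le\eta_n .
\]
If $I_n\subset[-10,10]$, then \eqref{eq_flow} and \eqref{eq_ideal} place $J_n$ in an integer translate of $[1/4-\eta_n,3/4+\eta_n]$.

(ii) Here the values of $u_n$ on $P_n^{-1}(X_n)$ lie within $15t_{n+1}$ of one integer. By \eqref{eq_band} and \eqref{eq_formula}, $J_n$ lies in an integer translate of $[-1/4-\eta_n,1/4+\eta_n]$. The integer is $0$, since $J_n$ meets $[-1/2,1/2]$.

(iii) Since $n-1$ is active, there is a point $(x,y)\in H_n\times J_n$ with
\[
|x+t_nB_{n-1}(y)|\le\omega_{n-1}.
\]
Choose $\tau\in I_n$ with $|\xi_n(\tau)-x|\le\theta_n$. Then $|\xi_n(\tau)|\le0.6\,t_n<\xi_n(1)$, so $|\tau|\le1$. By \eqref{eq_xi_inf} and \eqref{eq_central},
\begin{equation}\label{eq_cross}
|\tau+B_{n-1}(y)|\le14t_n^2+\frac{2\theta_n+\omega_{n-1}}{t_n}\le\frac{\eta_{n-1}}{10}.
\end{equation}
In particular $\tau\in[-0.52,0.01]$.

Since $n+1$ is active, (ii) gives $J_{n+1}\subset[-1/4-\eta_{n+1},1/4+\eta_{n+1}]$. No non-zero integer translate of this interval contains $\tau$. Hence $I_n=J_{n+1}$ and $|\tau|\le1/4+\eta_{n+1}$. Now \eqref{eq_cross} gives $B_{n-1}(y)<1/4+\eta_{n-1}$. By \eqref{eq_B},
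\[
\dist(y,\Z)<1/4-\eta_{n-1}<1/4-\eta_n .
\]
As $y\in J_n$ and $I_n\subset[-1,1]$, part (i) shows that $n$ is active.
\end{proof}

Part (iii) is the reason for the shear $B_n$ in the definition of $S_n$. It prevents a fiber from being magnified at every second level only.

\begin{lem}\label{lem_fibers}
Every fiber of $h_1$ with more than one point lies over $\Z^2+\Z\alpha_1$. For each $m$ there are, modulo $\Z^2$, only finitely many fibers of diameter greater than $2^{-m}$. If $h_1$ has a fiber with more than one point, then $h_n^{-1}(0)$ lies in the $\eta_n$-neighbourhood of $Q_n$ for all large $n$.
\end{lem}

\begin{proof}
Suppose that $\diam X>2^{-m}$, and let $n\ge m$. If neither $n$ nor $n+1$ were active, then Lemma~\ref{lem_active}(i) and \eqref{eq_width} would give $\diam X_n\le\eta_n$. By the Lipschitz bounds of Lemma~\ref{lem_tower} and by \eqref{eq_eta}, we would get $\diam X\le L_n\eta_n\le2^{-n}$, a contradiction. So one of any two consecutive levels from $m$ on is active. By Lemma~\ref{lem_active}(iii), every level $n\ge m+1$ is active.

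Now let $n\ge m+2$. Then $I_n=J_{n+1}$, so $P_n^{-1}(X_n)=X_{n+1}+ie_1$ for an integer $i$. That is, $X_n=P_n(X_{n+1})+ie_2$. We have $|u_n|\le15t_{n+1}$ on $X_{n+1}$. So the second coordinates of the points of $P_n(X_{n+1})$, like those of $X_n$, lie in $[-1/4-\eta_n,1/4+\eta_n]$. Hence $i=0$ and
\[
X_n=P_n(X_{n+1})\qquad\text{for }n\ge m+2 .
\]
By \eqref{eq_ideal} and Lemma~\ref{lem_active}(ii), $X_n$ lies in the $\eta_n$-neighbourhood of $Q_n$. The points $h_n(X_n)$ are bounded and satisfy $h_n(X_n)=A_nh_{n+1}(X_{n+1})$. So they vanish by \eqref{eq_contract}. Thus $X_n=h_n^{-1}(0)$ for $n\ge m+2$, which proves the last assertion.

For $j\le m+1$ we have $X_j=P_j(X_{j+1}+k_j)$ with $k_j\in\Z^2$. All the sets $X_j$ lie in $[-7,7]^2$, so each $k_j$ belongs to a finite set that does not depend on $X$. This leaves finitely many possibilities for $X_1$. Finally, $h_j(X_j)=A_j(h_{j+1}(X_{j+1})+k_j)$, so \eqref{eq_groups} gives $h_1(X_1)\in\Z^2+\Z\alpha_1$.
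\end{proof}

\begin{lem}\label{lem_disk}
The fiber $h_1^{-1}(0)$ is a closed topological disk.
\end{lem}

\begin{proof}
Let $\iota_n=\Pi_n\circ q_n\colon\partial Q_1\to\R^2$. This is a parametrization of the Jordan curve that bounds $\Pi_n(Q_n)$. By Lemma~\ref{lem_boundary} and \eqref{eq_ideal}, we have $|P_n\circ m_n-\Id|\le6\eta_n$ on $\partial Q_n$. So \eqref{eq_Pi} gives
\[
|\iota_{n+1}-\iota_n|\le6L_n\eta_n .
\]
By \eqref{eq_eta}, the maps $\iota_n$ converge uniformly to a map $\iota$, and $|\iota-\iota_n|\le\mu_n/10$. If $|p-p'|\ge1/(2n)$, then $|\iota_n(p)-\iota_n(p')|\ge\mu_n$ by \eqref{eq_Pi}, and hence $\iota(p)\ne\iota(p')$. Thus $\iota$ is a Jordan curve. Let $\Delta$ be the closed disk that it bounds.

Let $z\in\Int\Delta$. For large $n$ the curve $\iota_n$ has non-zero winding number about $z$, so $z\in\Pi_n(Q_n)$. Then $h_1(z)\in A_1\cdots A_{n-1}(h_n(Q_n))$, and these sets shrink to $0$. By continuity, $\Delta\subset h_1^{-1}(0)$.

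In particular, the last assertion of Lemma~\ref{lem_fibers} applies. By \eqref{eq_Pi}, the set $h_1^{-1}(0)=\Pi_n(h_n^{-1}(0))$ lies within $L_n\eta_n\le2^{-n}$ of $\Pi_n(Q_n)$ for large $n$. Let $z\notin\Delta$. For large $n$ the curve $\iota_n$ has winding number zero about $z$ and stays a definite distance from $z$. So $z$ stays a definite distance from $\Pi_n(Q_n)$, and therefore $z\notin h_1^{-1}(0)$.
\end{proof}

\subsection{Proof of Theorem A}

\begin{proof}[Proof of Theorem A]
Take $a_1=\max\{a,1\}$. Choose $t_1$ and $\delta_1$ as in section~\ref{subsec_tower}, so small that $\|M_{t_1}-\Id\|_{a_1}+\delta_1\le\delta$. Let $F=R_1$ and $\alpha=\alpha_1$, and let $f$ and $h$ be the maps of $\T^2$ induced by $R_1$ and $h_1$. Then $f$ is a real-analytic diffeomorphism satisfying (i). By Lemma~\ref{lem_semi}, $\alpha$ is irrational, $h$ is homotopic to the identity, and $h\circ f=T_\alpha\circ h$.

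Each fiber of $h_1$ is disjoint from its non-zero integer translates, so it projects homeomorphically onto a fiber of $h$. By Lemma~\ref{lem_disk}, $D=h^{-1}(0)$ is a closed disk. The sets $f^k(D)=h^{-1}(k\alpha)$ are pairwise disjoint, since $T_\alpha$ has no periodic points. The remaining claims of (ii) and (iii) are contained in Lemma~\ref{lem_fibers}.
\end{proof}

We finish with the proofs of the corollaries.

\begin{proof}[Proof of Corollary~\ref{cor_sierp}]
We use only that the non-trivial fibers of $h$ form a non-empty countable family of closed disks $D_k$ whose diameters tend to zero. Put $\MM=\T^2\setminus\bigcup_k\Int D_k$. This set is compact and invariant. Call a point \emph{regular} if it is a whole fiber of $h$. Every minimal set is mapped by $h$ onto $\T^2$, so it contains all regular points.

Let $U$ be a connected open neighbourhood of a point of $\MM$. Then $U$ is not contained in a fiber, so $h(U)$ is connected and has more than one point. It is therefore uncountable, and $U$ contains a regular point. Hence every minimal set contains $\MM$, and $\MM$ is the unique minimal set. The open disks $\Int D_k$ are wandering, so $\MM$ is also the non-wandering set.

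By compactness, every neighbourhood of a regular point $z$ contains the preimage of a neighbourhood of $h(z)$. The points $h(D_k)$ form a non-empty $T_\alpha$-invariant set, which is dense, so this preimage contains one of the disks. Thus $\bigcup_k\Int D_k$ is dense. The set $\MM$ is a decreasing intersection of continua, obtained by removing finitely many of the open disks at a time. So $\MM$ is a continuum, and hence a Sierpi\'nski set.

Finally, join two nearby points of $\MM$ by a short segment. Replace each maximal open subsegment lying in some $\Int D_k$ by the arc of $\partial D_k$ of smaller diameter with the same endpoints. Since $\diam D_k\to0$, the diameters of these arcs tend to zero with the distance between their endpoints, uniformly in $k$. The result is a path in $\MM$ of small diameter. So $\MM$ is locally connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_dense}]
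Choose $p\in\Z^2$ and an integer $q\ge1$ with $|v-p/q|\le\delta/2$. Let $R_1$ and $h_1$ be the lifts constructed above, with $qa$ and $\delta/2$ in place of $a$ and $\delta$. Put
\[
F(z)=\frac{R_1(qz)+p}{q},\qquad\widetilde h(z)=\frac{h_1(qz)}{q}.
\]
Then $F$ satisfies the required estimate, and $\widetilde h\circ F=\widetilde h+(\alpha_1+p)/q$. The vector $(\alpha_1+p)/q$ is irrational. On the torus, the non-trivial fibers of $\widetilde h$ are countably many closed disks whose diameters tend to zero. So the proof of Corollary~\ref{cor_sierp} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_higher}]
Choose $\gamma\in\R^{d-2}$ such that $1$ and the coordinates of $(\alpha,\gamma)$ are rationally independent. Then $h\times\Id$ semi-conjugates $f\times T_\gamma$ to a minimal translation, and $\Int D\times\T^{d-2}$ is a wandering domain.
\end{proof}

\section{Concluding remarks}

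The construction does not prescribe the rotation vector. Each return time $N_n$ has to be large in terms of everything chosen before it, so the method gives no control on how well $\alpha$ is approximated by rational vectors. This leaves the following.

\begin{quest}[Diophantine rotation vectors]
Can a real-analytic diffeomorphism of $\T^2$ that is semi-conjugate to a Diophantine translation have a wandering domain?
\end{quest}

The minimal sets obtained here are of type I in the classification of \cite{kwakkel}: all their complementary domains are disks. In our construction the blow-up is closed again at the cut of every level, so it produces no wandering essential annuli.

\begin{quest}[Other types of minimal sets]
Can a real-analytic non-resonant diffeomorphism of $\T^2$ have a wandering essential annulus? Can it have a Cantor minimal set?
\end{quest}

\end{document}
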